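\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\G{{\mathbb G}}
\def\O{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\cC{{\mathcal C}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\gon}{gon}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\title{\uppercase{Expansion for the \'etale coverings of arithmetic schemes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

The subject of this article is a spectral constraint on the \'etale coverings of a scheme $\cX$ of finite type over $\Z$. We shall show that, if $\cX$ is normal and has a section, its coverings form a family of expanders.

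The background is a question of finiteness. The abelian quotients of $\pi_1(\cX)$ are finite, by work of Katz--Lang \cite{KL} and Schmidt \cite{Sc}. For arithmetic surfaces, the whole group was shown to be trivial or finite under positivity assumptions by Bost \cite{Bo} and Bost--Charles \cite{BC}, and the latter asked whether it can ever be infinite. On the generic fibre, a parallel question on coverings in which a rational point splits completely goes back to Ihara and to Frey--Kani--V\"olklein \cite{FKV}. Very recently Chenal \cite{Ch} and Keller--Pagano \cite{KP} have constructed infinite towers over $\Z$, by the method of Golod--Shafarevich.

\medskip

This opens the problem of what is left of finiteness, that is, of which infinite towers can occur. It was taken up by Steklov \cite{St}, who proves in great generality that the groups in question are FAb: every open subgroup has finite abelianization. To our knowledge this is the strongest general restriction available. It says nothing about towers with long bottlenecks, and it leaves undecided whether the monodromy of an infinite tower can be amenable, or of subexponential growth.\footnote{We have not seen these particular questions stated in print.}

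We shall prove that it cannot. More precisely, the monodromy has Lubotzky's property $(\tau)$, as for congruence coverings in Selberg's theorem. We shall also obtain a slightly weaker bound for varieties over number fields, with no integrality assumption at all.

\bigskip

Let us fix the terminology. Number fields are subfields of $\C$. Let $X$ be a normal variety over a number field $K$ (integral, separated, of finite type), with a point $x\in X(K)$. We put $\Gamma=\pi_1(X(\C),x)$ and we fix a finite set $S$ of generators of $\Gamma$.

Let $L/K$ be a finite extension. A {\it split covering over $L$} is a connected finite \'etale $Y\to X_L$, of degree $N\ge2$, whose fibre $F$ above $x$ consists of $N$ points rational over $L$. Having a rational point, $Y$ is geometrically connected, so $\Gamma$ permutes $F$ transitively. The resulting permutation group $G$ is the {\it monodromy group}. For $f:F\to\R$, with mean value $\bar f$, we set
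\begin{equation*}
V(f)=\sum_{y\in F}(f(y)-\bar f)^2,\qquad E(f)=\sum_{\gamma\in S}\sum_{y\in F}(f(\gamma y)-f(y))^2 .
\end{equation*}
The {\it spectral gap} $\lambda(Y)$ is the minimum of $E(f)/V(f)$ over the non-constant $f$. It is the least nonzero eigenvalue of the Laplacian of the Schreier graph on $F$. If $\gamma\in\Gamma$ is a word of length $\ell$ in $S^{\pm1}$, the triangle inequality gives
\begin{equation}\label{E.word}
\sum_{y\in F}(f(\gamma y)-f(y))^2\le \ell^2E(f).
\end{equation}
So a change of $S$ alters $\lambda(Y)$ by a bounded factor.

\medskip

Our main result is the following.

\begin{theorem}\label{T.1}
Let $\cX$ be a normal integral scheme, separated and of finite type over $\O_K$, with a section $x$. There is $c>0$ such that
\begin{equation*}
\lambda(\cY_K)\ge c
\end{equation*}
for every connected finite \'etale $\cY\to\cX$, of degree $\ge2$, in which $x$ splits completely. If $K=\Q$, this holds for ALL connected finite \'etale coverings of degree $\ge 2$.
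\end{theorem}

NOTE: (i) The last assertion follows from the first one, since $\Spec\Z$ is simply connected. It says that $\Gamma$ has property $(\tau)$ with respect to the finite quotients of $\pi_1(\cX)$ (see \cite{Lu}). Neither properness nor any bound on the dimension is required.

(ii) If the maximal unramified extension of $K$ is finite, we may replace $K$ by it. The splitting is then automatic, and we get $(\tau)$ for the image of the geometric fundamental group in $\pi_1(\cX)$.

\medskip

When the coverings are only \'etale on the generic fibre, and their field of definition varies, we have:

\begin{theorem}\label{T.2}
Let $X$ be a normal variety over $K$ and $x\in X(K)$. There is $c>0$ such that every split covering $Y$, over any finite extension $L/K$, with monodromy group $G$, satisfies
\begin{equation*}
\lambda(Y)\ge \frac{c}{([L:K]\log|G|)^2}.
\end{equation*}
If $X$ is proper, then $\lambda(Y)\ge c/([L:K]\log|G|)$.
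\end{theorem}

NOTE: (i) For $L=K$, the Galois split coverings correspond to the finite quotients of the $K$-rational geometric fundamental group of \cite{FKV}. By the Alon--Milman bound \cite{AM}, namely ${\rm diam}\ll\lambda^{-1/2}\log N$, their Cayley graphs have diameter $O(\log^2|G|)$. In Theorem \ref{T.1} the diameter is $O(\log N)$.

(ii) Read backwards, the theorem is a lower bound for $[L:K]$: a covering with a narrow bottleneck can only split over a large field. For abelian varieties, lower bounds for the fields generated by torsion points were obtained by Masser \cite{Ma}, through transcendence theory. Here $G$ is an arbitrary finite group.

\medskip

We go through some examples and an application before turning to the proofs.

\subsection{A few examples}

TOWERS OVER $\Z$. In \cite{KP} one finds a regular projective surface over $\Z$, with a section, and a tower of \'etale Galois coverings of degrees $2^n$. The construction counts classes in cohomology modulo $2$ and gives no information on the shape of the complex curves. By Theorem \ref{T.1}, the Cayley graphs of these $2$-groups, for the generators coming from the surface group, are expanders. The same holds for the tower in \cite{Ch}.

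\medskip

DIVISION POINTS. Take $X=\G_m$, $x=1$, and the $n$-th power map. It is split over $L=\Q(\mu_n)$, of degree $\le n$, and $\lambda=4\sin^2(\pi/n)$. Hence the exponent $2$ of $[L:K]$ in Theorem \ref{T.2} cannot be lowered.

Next take an elliptic curve with complex multiplication defined over $K$, and multiplication by $n$. Now $[L:K]\le n^2$, and again $\lambda=4\sin^2(\pi/n)$ for a basis $S$ of $\Gamma$. So the exponent $1$ is best possible in the proper case.

\medskip

A BRANCH GROUP. Let $X$ be a projective curve of genus $\ge3$. Then $\Gamma$ maps onto a free group of rank $3$, and so onto the first Grigorchuk group. The action on the binary tree defines coverings $Y_n$ of degree $2^n$. This is a finitely generated torsion group, so its closure is FAb, and the results quoted above do not prevent the whole tower from being split over $K$.

However, the Schreier graph at level $n$ is a path, with loops and multiple edges \cite{BG}. Taking for $f$ the position along the path, we find $\lambda(Y_n)\ll4^{-n}$. Also $\log|G|\le2^n$, because $G$ is a $2$-group acting faithfully on $2^n$ letters. By Theorem \ref{T.2}, any field over which $Y_n$ is split has degree $\gg2^n$.

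\subsection{Gonality and points of bounded degree}

Ellenberg--Hall--Kowalski \cite{EHK} showed how expansion forces the gonality to grow, and drew diophantine consequences. In our setting the gonality can be bounded directly. For a curve $Y$, we write $\gon(Y)$ for the least degree of a non-constant rational function on $Y_\C$.

\begin{theorem}\label{T.3}
Suppose that $X$ is a curve. There is $c>0$ such that the coverings of degree $N$ satisfy $\gon(Y)\ge cN$ in the situation of Theorem \ref{T.1}, and $\gon(Y)\ge cN/([L:K]\log|G|)$ in the situation of Theorem \ref{T.2}.
\end{theorem}

By Frey's consequence \cite{Fr} of a theorem of Faltings, $Y$ has only finitely many points of degree $<\gon(Y)/2$ over any number field. Thus the curves in the towers of \cite{Ch} and \cite{KP} have, over every number field, only finitely many points of degree up to a fixed positive multiple of their genus.

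\section{Our method - The case of curves}

We shall rely on the arithmetic Hodge index theorem. Let $\cY$ be a regular integral scheme, projective and flat over $\O_L$, whose generic fibre is a geometrically connected curve. Let $\cY(\C)$ be the disjoint union of the Riemann surfaces attached to the embeddings of $L$.

An {\it arithmetic divisor} is a pair $(D,g)$, where $D$ is a divisor on $\cY$ and $\|1_D\|^2=e^{-g}$ defines a smooth metric on $\O(D)$ over $\cY(\C)$, invariant under complex conjugation. We write $\overline\O(D)$ for this hermitian line bundle and $\mu(g)=dd^cg+\delta_D$ for its curvature, where $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The intersection pairing is symmetric and bilinear. When $D'$ is a section or is zero, it is given by
\begin{equation}\label{E.pair}
(D,g)\cdot(D',g')=\widehat\deg\bigl(\overline\O(D)|_{D'}\bigr)+\frac12\int_{\cY(\C)}g'\,\mu(g).
\end{equation}

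\medskip

{\bf Hodge index theorem} (Faltings \cite{Fa}, Hriljac \cite{Hr}; see \cite{Mo} for arbitrary smooth metrics): {\it If $D$ has degree $0$ on the generic fibre, then $(D,g)^2\le0$.}

\medskip

By homogeneity and continuity this extends to real linear combinations of arithmetic divisors.

Bost \cite{Bo} applied this theorem to the preimage of a section, with Green functions supported on a domain around it, in order to prove Lefschetz theorems. This requires the section to have non-negative self-intersection. We follow the same line when the self-intersection is negative. Connectedness is then lost; our point is that, if the metric is perturbed by an arbitrary function, the theorem turns into a Poincar\'e inequality whose constant does not depend on the covering.

\bigskip

THE SETTING

In this section $X=C$ is a smooth curve, with smooth projective model $\tilde C$, and we assume $\sqrt{-1}\in K$. All constants denoted $B$ or $c$ are positive and independent of $L$ and of the covering.

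For each embedding of $K$ we fix a closed coordinate disc $\{|z|\le1\}$ centred at $x$ in the corresponding affine or projective surface $C(\C)$, compatibly with complex conjugation. We call $\Delta$ the disc attached to the inclusion $K\subset\C$. Choose a smooth convex function $\psi(u)$, equal to $\max(0,u-1)$ for $|u-1|\ge1/2$. Put
\begin{equation*}
g=\psi(-\log|z|^2)\ \text{ on the discs},\qquad g=0\ \text{ elsewhere}.
\end{equation*}
This is a Green function for $x$. On each disc its curvature $\mu$ is a smooth probability measure. For an embedding of $L$ we use the data attached to its restriction to $K$.

Let $\cZ$ be an integral projective flat model of $\tilde C_L$ over $\O_L$, smooth along the section $s$ which extends $x$. We define
\begin{equation*}
\kappa(\cZ)=-\widehat\deg\bigl(\overline\O(s)|_s\bigr)-\frac12\int_{\cZ(\C)}g\,\mu ,
\end{equation*}
the opposite of the self-intersection of $(s,g)$. This number has two evident properties:

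\smallskip

(a) it is multiplied by $[L':L]$ under base change to $\O_{L'}$;

(b) it increases by $\log Nv$ if we blow up the point of $s$ above a finite place $v$, since $\O(s)|_s$ gets multiplied by the prime ideal of $v$.

\smallskip

Let $Y\to C_L$ be a split covering, with smooth projective model $\tilde Y$. We say that $\cZ$ is {\it adapted} to $Y$ if the normalization of $\cZ$ in the function field of $Y$ is \'etale above a neighbourhood of $s$. Suppose this is so, and write $\kappa=\kappa(\cZ)$. The argument rests on three facts.

\medskip

{\bf A}. {\it The points of the fibre give an orthogonal system.} Resolve the singularities of the normalization, without changing its regular locus \cite[8.3.44]{Li}. We obtain a regular projective model $\cY$ of $\tilde Y$, still \'etale above a neighbourhood of $s$. The preimage of $s$ is finite \'etale over $\O_L$ and generically split. Hence it consists of $N$ {\it disjoint} sections $s_y$, for $y\in F$.

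Each of our discs lifts to $N$ disjoint discs. Let $g_y$ be the pull-back of $g$ on the discs centred at the conjugates of $y$, extended by $0$, and let $\mu_y$ be its curvature. Put $\hat s_y=(s_y,g_y)$. For $y\ne y'$ both the sections and the supports of the Green functions are disjoint, while near $s_y$ the covering identifies $\overline\O(s_y)$ with $\overline\O(s)$. So (\ref{E.pair}) gives
\begin{equation}\label{E.orth}
\hat s_y\cdot\hat s_{y'}=0\quad(y\ne y'),\qquad \hat s_y^2=-\kappa .
\end{equation}

\medskip

{\bf B}. {\it A Poincar\'e inequality.} From now on $\tilde Y(\C)$ is the connected surface attached to the inclusion $L\subset\C$. For a real function $\varphi$ on it we put
\begin{equation*}
\Dir(\varphi)=\int_{\tilde Y(\C)}|\nabla\varphi|^2,\qquad m_\varphi(y)=\int_{\tilde Y(\C)}\varphi\,\mu_y\quad(y\in F).
\end{equation*}
The first integral depends only on the conformal structure. We claim that $\kappa>0$ and that, for all $\varphi$ in the Sobolev space $W^{1,2}$,
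\begin{equation}\label{E.poin}
V(m_\varphi)\le\frac{\kappa}{4\pi}\Dir(\varphi).
\end{equation}

By density we may take $\varphi$ smooth. The inclusion $L\subset\C$ is not real. So we may extend $\varphi$ to an invariant function $\Phi$ on $\cY(\C)$, transporting it to the conjugate surface and putting $\Phi=0$ on all the others. By (\ref{E.pair}),
\begin{equation*}
\hat s_y\cdot(0,\Phi)=m_\varphi(y),\qquad (0,\Phi)^2=\frac12\int\Phi\,dd^c\Phi=-\frac1{4\pi}\Dir(\varphi).
\end{equation*}
Let $a_y$ be real numbers with sum $0$, and let $\varepsilon\in\R$. Apply the index theorem to $\sum a_y\hat s_y+(0,\varepsilon\Phi)$. Using (\ref{E.orth}) we find
\begin{equation*}
-\kappa\sum_y a_y^2+2\varepsilon\sum_y a_ym_\varphi(y)-\frac{\varepsilon^2}{4\pi}\Dir(\varphi)\le0 .
\end{equation*}
Suppose that $V=V(m_\varphi)>0$, so that also $\Dir(\varphi)>0$. The choice $a_y=m_\varphi(y)-\overline{m_\varphi}$, $\varepsilon=4\pi V/\Dir(\varphi)$ yields $4\pi V^2/\Dir(\varphi)\le\kappa V$, which is (\ref{E.poin}). Such a $\varphi$ exists because $N\ge2$, so $\kappa>0$. Then (\ref{E.poin}) also holds when $V=0$.

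\medskip

{\bf C}. {\it From the graph to the surface.} For every $f:F\to\R$ there is a Lipschitz function $\varphi$ on $\tilde Y(\C)$ with $m_\varphi=f$ and
\begin{equation}\label{E.ext}
\Dir(\varphi)\le B\Bigl(E(f)+\sqrt{E(f)V(f)}\Bigr).
\end{equation}
The square root may be omitted if $C$ is projective.\footnote{In the projective case this is the comparison of Brooks \cite{Br} and Burger. We give the argument because here the punctures are filled in, with unbounded ramification.}

To see this, remove from $C(\C)$ small disjoint open punctured coordinate discs around the points of $\tilde C-C$, away from $\Delta$. We are left with a compact surface $M$ with fundamental group $\Gamma$. Let $M'$ be its universal covering and $\Delta'$ a lift of $\Delta$. The part of $Y(\C)$ above $M$ is $\Gamma\backslash(M'\times F)$, and the disc centred at $y$ is the image of $\Delta'\times\{y\}$.

There is a smooth compactly supported $\theta\ge0$ on $M'$ with $\sum_{\gamma}\theta(\gamma^{-1}P)=1$ for all $P$, and $\theta=1$ on $\Delta'$. Indeed, take a finite partition of unity on $M$ subordinate to simply connected open sets, one term of which equals $1$ on $\Delta$; lift each term to a single sheet, and add. Define
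\begin{equation*}
\varphi(P,y)=\sum_{\gamma\in\Gamma}\theta(\gamma^{-1}P)\,f(\gamma^{-1}y).
\end{equation*}
This is $\Gamma$-invariant and equals $f(y)$ on $\Delta'\times\{y\}$, so $m_\varphi=f$.

Let $P$ vary in a fixed compact subset of $M'$ whose interior projects onto $M$. Then only the $\gamma$ in a fixed finite set contribute, and
\begin{equation*}
\begin{split}
d\varphi(P,y)&=\sum_\gamma\bigl(f(\gamma^{-1}y)-f(y)\bigr)\,d\bigl(\theta(\gamma^{-1}P)\bigr),\\
\varphi(P,y)-\bar f&=\sum_\gamma\theta(\gamma^{-1}P)\bigl(f(\gamma^{-1}y)-\bar f\bigr).
\end{split}
\end{equation*}
Square, sum over $y$, and use (\ref{E.word}). For a fixed conformal metric on $M$, we get
\begin{equation}\label{E.point}
\sum_{y}|\nabla\varphi(P,y)|^2\le B\,E(f),\qquad \sum_{y}|\varphi(P,y)-\bar f|^2\le B\,V(f),
\end{equation}
uniformly in $P$. So the part above $M$ contributes at most $B\,E(f)$ to $\Dir(\varphi)$. This settles the projective case.

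The rest of $\tilde Y(\C)$ is a disjoint union of discs $\{|w|<1\}$, each mapping to a disc around a puncture by $w\mapsto w^e$, for some $e\ge1$. We extend $\varphi$ harmonically to each of them. Let $\omega=\arg w$, let $\vartheta=e\omega$ be the angle on the base, and let $\sum c_ke^{ik\omega}$ be the boundary value of $\varphi-\bar f$. The Dirichlet integral over the disc is
\begin{equation*}
2\pi\sum_k|k||c_k|^2\le\Bigl(\int|\partial_\omega\varphi|^2d\omega\int|\varphi-\bar f|^2d\omega\Bigr)^{1/2}
=\Bigl(\int|\partial_\vartheta\varphi|^2d\vartheta\int|\varphi-\bar f|^2d\vartheta\Bigr)^{1/2},
\end{equation*}
all integrals being over the whole boundary circle. Note that $e$ has disappeared. Summing over the discs, by Cauchy--Schwarz and (\ref{E.point}), we obtain at most $B\sqrt{E(f)V(f)}$. This proves (\ref{E.ext}).

\medskip

We collect the outcome in the following statement.

\begin{proposition}\label{P.key}
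There is $c>0$, depending only on $C$, $x$, $S$ and the choices above, with the following property. If a split covering $Y\to C_L$ of degree $N$ has an adapted model $\cZ$, then $\kappa=\kappa(\cZ)$ is positive and
\begin{equation*}
\lambda(Y)\ge c/\kappa^2,\qquad \gon(Y)\ge cN/(1+\kappa).
\end{equation*}
If $C$ is projective, then $\lambda(Y)\ge c/\kappa$.
\end{proposition}

\begin{proof}
Choose $f$ with $V(f)=1$ and $E(f)=\lambda=\lambda(Y)$. By (\ref{E.poin}) and (\ref{E.ext}) we have $1\le B\kappa(\lambda+\sqrt\lambda)$, and $1\le B\kappa\lambda$ in the projective case. Since $\lambda\le4|S|$, the bounds for $\lambda$ follow.

For the gonality we use the device of Hersch \cite{He} and Li--Yau \cite{LY}. Let $h:\tilde Y(\C)\to\P_1(\C)$ be holomorphic of degree $d\ge1$, and view the target as the unit sphere in $\R^3$. The image of the measure $\sum_y\mu_y$ has no atoms. By Hersch's lemma we can therefore compose $h$ with a M\"obius transformation so that this image has barycentre $0$. The vectors $m_y=\int h\,\mu_y$ then have sum $0$, and the Dirichlet integrals of the three coordinates of $h$ add up to $8\pi d$. Now
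\begin{equation*}
N=\sum_y\int|h|^2\mu_y=\sum_y|m_y|^2+\sum_y\int|h-m_y|^2\mu_y .
\end{equation*}
The first sum on the right is at most $2\kappa d$, by (\ref{E.poin}) applied to each coordinate. The second is at most $Bd$, by the ordinary Poincar\'e inequality on the fixed disc $\Delta$, applied on its $N$ disjoint lifts. Hence $N\le(2\kappa+B)d$.
\end{proof}

\subsection{Proof of Theorem \ref{T.1}}\label{SS.one}

If $\dim X=0$ there are no split coverings, so we assume $n=\dim X\ge1$.

\medskip

\noindent{\bf Reduction to a curve}: {\it There are a finite extension $K'\ni\sqrt{-1}$ of $K$, a smooth geometrically connected curve $C/K'$, a point $x'\in C(K')$, and a morphism $j:C\to X_{K'}$ with $j(x')=x$, such that $\pi_1(C(\C),x')\to\Gamma$ is onto. If $X$ is proper, $C$ may be taken projective.}

\medskip

For $n=1$ take $C=X_{K'}$. For $n\ge2$ we work over $\overline\Q$. By Chow's lemma and resolution of singularities, there is a proper birational $X_1\to X$ with $X_1$ smooth and quasi-projective. Blow up a point above $x$. We get a smooth quasi-projective $X_2$, containing a copy of $\P_{n-1}$ which maps to $x$. Since $X$ is normal, the fundamental group of a dense open subset maps onto $\Gamma$, and hence so does that of $X_2(\C)$.

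Embed $X_2$ in a projective space and cut with a general linear subspace of codimension $n-1$. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, 1.2]{GM}, the section is a smooth connected curve $C$ whose fundamental group maps onto that of $X_2(\C)$. The linear subspace meets the above $\P_{n-1}$, which is closed and of dimension $n-1$; this provides $x'$. If $X$ is proper then $X_2$ and $C$ are projective. All these data are defined over some $K'$, and the claim is proved.

A split covering of $X$ over $L$ pulls back to a split covering of $C$ over $LK'$, with the same fibre and the same monodromy group. By (\ref{E.word}), the spectral gap of the former is at least a fixed positive multiple of that of the latter.

\medskip

\noindent{\bf The model}: Now let $\cX$ be as in Theorem \ref{T.1}, and apply the above to $X=\cX_K$. A connected finite \'etale $\cY\to\cX$ is normal, hence integral. So, if $x$ splits in it, $\cY_K$ is a split covering over $K$.

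By Nagata's theorem, $\cX$ is open in a scheme $\bar\cX$ proper over $\O_K$. Take any projective model $\cC_0$ of $\tilde C$ over $\O_{K'}$, and resolve the singularities of the closure of the graph of $j$ in $\cC_0\times_{\O_K}\bar\cX$. We obtain a regular model $\cC$ of $\tilde C$, which is projective \cite[8.3.16]{Li}, and a morphism $\cC\to\bar\cX$ extending $j$. Being regular, $\cC$ is smooth along the section $s$ defined by $x'$.

The composite of $s$ with $\cC\to\bar\cX$ agrees generically with $x$, hence everywhere. So the preimage $\mathcal U$ of $\cX$ is an open neighbourhood of $s$. For every $\cY$ as in the theorem, $\cY\times_\cX\mathcal U$ is finite \'etale over the regular scheme $\mathcal U$. It is therefore the normalization of $\mathcal U$ in the pulled-back covering.

Thus the single model $\cC$ is adapted to all these coverings at once. Proposition \ref{P.key}, with the constant $\kappa=\kappa(\cC)$, proves Theorem \ref{T.1} and the first assertion of Theorem \ref{T.3}.

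\section{Coverings with vertical ramification}\label{S.vert}

A covering of the generic fibre may ramify along the special fibres, and then the points of $F$ collide modulo some primes. We shall separate them by blowing up, at a cost which is logarithmic in $|G|$.\footnote{That an \'etale covering of a $p$-adic disc splits over a smaller disc, of radius controlled by the degree, is due to Dwork--Robba \cite{DR}. We need a bound in terms of the $p$-part of $|G|$, and prove one in S4 and S5 by lifting an idempotent.}

The construction takes six steps.

\medskip

S1. By the reduction in \S\ref{SS.one} we may assume that $X=C$ is a smooth curve and $\sqrt{-1}\in K$. Fix a regular projective model $\cC$ of $\tilde C$ over $\O_K$. After finitely many blow-ups we may suppose that the section $s$ does not meet the closure of $\tilde C-C$.

Let $Y$ be a split covering over $L$, with monodromy group $G$, and put $\cZ_0=\cC\otimes\O_L$. This model is smooth along $s$, and $\kappa(\cZ_0)=[L:K]\kappa(\cC)$.

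\bigskip

S2. Number the points of $F$ as $y_1,\dots,y_N$. Let $Y'$ be the connected component of the $N$-fold fibre power of $Y$ over $C_L$ which contains $(y_1,\dots,y_N)$. It is a split covering over $L$, and in particular geometrically connected. Its fibre is the $G$-orbit of that point. Hence it is Galois with group $G$, acting by permutation of the factors.

Fix a finite place $v$ of $L$, of residue characteristic $p$. Let $O$ be the completion of $\O_L$ at $v$, and $\pi\in\O_L$ a uniformizer, with $v(\pi)=1$. The completed local ring of $\cZ_0$ at the point of $s$ above $v$ is $A=O[[t]]$, where $t$ is a local equation of $s$. By S1, $\Spec A[1/\pi]$ maps into $C_L$. So $Y'$ defines a finite \'etale $A[1/\pi]$-algebra $R$ which is a $G$-torsor, and $R/tR$ is a product of copies of $O[1/\pi]$.

Let $B$ now denote the integral closure of $A$ in $R$. It is finite over $A$, and $B[1/\pi]=R$. Being normal of dimension $2$, it is Cohen--Macaulay, and so it is a free $A$-module.

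\bigskip

S3. Suppose that $p$ does not divide $|G|$. We claim that $B$ is \'etale over $A$.\footnote{The same argument is used in \cite{Ch}.} By Abhyankar's lemma \cite[XIII, 5.3]{SGA}, over the strict henselization of $A$ each connected component of $\Spec R$ is obtained by extracting an $e$-th root of $\pi$, for some $e$. Setting $t=0$, we get an extension of $O[1/\pi]$ with ramification index $e$. But the fibre at $t=0$ is split. So $e=1$, as claimed.

\bigskip

S4. Suppose now that $p$ divides $|G|$, and put $\varpi=\pi|G|$. The trace form of $R$ over $A[1/\pi]$ is perfect. Hence it identifies ${\rm Hom}_A(B,A)$ with
\begin{equation*}
B^\vee=\{\beta\in R:\ \Tr(\beta B)\subset A\}.
\end{equation*}
We claim that $\varpi B^\vee\subset B$.

Since $B$ is free over the normal ring $A$, this may be checked at the primes of height one of $A$. At those different from $(\pi)$ we have $B^\vee=B$. After localizing and completing at $(\pi)$, the ring $B$ becomes a product of discrete valuation rings $D'$, each of degree $d$ dividing $|G|$ over a discrete valuation ring $D$ with uniformizer $\pi$. The module $B^\vee$ becomes the product of the inverse differents $\mathfrak d^{-1}$.

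We have $\Tr(\varpi^{-1})=d/(\pi|G|)\notin D$, so $\varpi^{-1}\notin\mathfrak d^{-1}$. As the fractional ideals of $D'$ are totally ordered, $\mathfrak d^{-1}\subset\varpi^{-1}D'$. This is the claim.

\bigskip

S5. In the situation of S4, put
\begin{equation*}
r_v=2v(\varpi)=2v(|G|)+2,\qquad A'=O[[u]],\qquad t=\pi^{r_v}u .
\end{equation*}
We show that the torsor $R$ becomes trivial over $A'[1/\pi]$.

Let $\epsilon_0$ be a primitive idempotent of $R/tR$. The map $b\mapsto\Tr(\epsilon_0b)$ is the projection of $B/tB$ to one factor $O[1/\pi]$, and takes values in $O$ by integrality. Since $B$ is free, it lifts to an $A$-linear map $B\to A$, that is, to some $\beta\in B^\vee$. The trace form of $R/tR$ is non-degenerate, so $\beta\equiv\epsilon_0\pmod{tR}$.

By S4, $\varpi\beta\in B$. Moreover $B\cap tR=tB$, because $B/tB$ has no $\pi$-torsion. Hence $(\varpi\beta)^2-\varpi(\varpi\beta)\in tB$, which means
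\begin{equation*}
\beta^2-\beta\in\frac{t}{\varpi^2}B .
\end{equation*}
Put $B'=B\otimes_AA'$. As $t/\varpi^2$ is $u$ times a unit, we have $\beta^2-\beta\in uB'$. So $B''=B'+B'\beta$ is a subring of $B'[1/\pi]$. It is finite over $A'$, hence $u$-adically complete, and $\beta$ is idempotent modulo $uB''$. Therefore there is an idempotent $\epsilon\in B''$ congruent to $\beta$ modulo $u$.

The factor $\epsilon B'[1/\pi]$ is finite \'etale over the domain $A'[1/\pi]$. Its rank can be computed at $u=0$, where $\epsilon$ becomes $\epsilon_0$, and so it equals $1$. Thus the torsor has a section, and is trivial.

\bigskip

S6. For each $v$ dividing $|G|$, blow up $r_v$ times in succession the point above $v$ on the strict transform of $s$. Let $\cZ$ be the resulting model. It is smooth along the section, and its completed local ring at the point above $v$ is the ring $A'$ of S5. At the other places it is the ring $A$ of S3.

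Our schemes are excellent, so normalization commutes with completion. By S3 and S5, at every closed point of the section the covering $Y'$ is trivialized by an \'etale extension of the completed local ring. The same is then true of its quotient $Y$. The branch locus being closed, $\cZ$ is adapted to $Y$.

\subsection{Conclusion}

It remains to estimate $\kappa(\cZ)$. We have
\begin{equation*}
\sum_v v(|G|)\log Nv=[L:\Q]\log|G|,
\end{equation*}
and $r_v\le4v(|G|)$ for every $v$ dividing $|G|$. By properties (a) and (b) of $\kappa$,
\begin{equation*}
\kappa(\cZ)\le[L:K]\,\kappa(\cC)+4[L:\Q]\log|G| .
\end{equation*}
Since $|G|\ge2$, it follows that $1+\kappa(\cZ)\ll[L:K]\log|G|$, with an implied constant independent of $L$ and $Y$. Proposition \ref{P.key} now gives Theorem \ref{T.2} and the second assertion of Theorem \ref{T.3}.

\medskip

NOTE: Only the primes dividing $|G|$ contribute. Also, the archimedean input consists of a single disc for each embedding of $K$, however small. Nothing is needed about the Jacobians of the coverings beyond the sign in the index theorem.

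\subsection{Discussion about amenable monodromy}

We come back to the finiteness question of \cite{BC}. Its answer is negative in general, but it becomes positive under any hypothesis of amenability.

\begin{proposition}\label{P.am}
Let $\cX$ be as in Theorem \ref{T.1}, with $K=\Q$, and let $Q$ be a continuous quotient of $\pi_1(\cX)$. Then $Q$ is finite if and only if the image of $\Gamma$ in $Q$ is amenable.
\end{proposition}

NOTE: (i) In particular, an infinite tower has monodromy of exponential growth.

(ii) This contains the FAb property of $\pi_1(\cX)$. Indeed, if some open subgroup had infinite abelianization, so would an open normal subgroup $H$, and $\pi_1(\cX)/\overline{[H,H]}$ would be infinite and virtually abelian. The converse fails for purely group-theoretical reasons: the Grigorchuk group is amenable, and its closure is infinite and FAb.

\begin{proof}
One direction is trivial. For the other we use a standard argument (see \cite{LW}). Suppose that $Q$ is infinite and that the image $\Lambda$ of $\Gamma$ is amenable. Given $\varepsilon>0$, choose a finite non-empty set $T\subset\Lambda$ with
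\begin{equation*}
\sum_{\gamma\in S}|\gamma T\,\triangle\,T|\le\varepsilon|T| .
\end{equation*}
Let $G$ be a finite quotient of $Q$, of order at least $2|T|$, into which $T$ injects. It defines a connected finite \'etale covering of $\cX$ with fibre $G$. The indicator function $f$ of the image of $T$ has $E(f)\le\varepsilon|T|$ and $V(f)\ge|T|/2$. So the spectral gap is at most $2\varepsilon$, which contradicts Theorem \ref{T.1} for small $\varepsilon$.
\end{proof}

\begin{remark}
Two points are left open. First, we do not know whether the factor $\log|G|$ in Theorem \ref{T.2} is needed when $L=K$. Removing it would give $(\tau)$ for the whole $K$-rational geometric fundamental group. Second, Theorem A of \cite{St} also covers schemes without a section, and coverings in which the section does not split because $K$ has an infinite unramified extension. Our argument uses a split fibre in an essential way, and does not decide whether $(\tau)$ holds in that generality.
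\end{remark}

\end{document}
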